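# The $\bar\partial$ equation in nuclear Fréchet spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Meise and Vogt, a nuclear Fréchet space on which the $\bar\partial$ equation is solvable must have a dominating norm. We prove the converse, for forms of all degrees. In the space of rapidly decreasing sequences we solve the equation on every pseudoconvex open set, and we deduce the Dolbeault isomorphism for manifolds of smooth maps.

## 0. Introduction

The usual spaces of smooth or holomorphic functions, such as $C^\infty(S^1)$, $\mathcal S(\mathbb R^n)$ and $\mathcal O(\mathbb C^n)$, are nuclear Fréchet spaces. The local theory of the equation $\bar\partial u=f$ on them goes back to Raboin [R], whose work implies that smooth closed $(0,1)$ forms are locally exact. On the *duals* of these spaces there is a global theory too: see Colombeau and Perrot [CP] for $(0,1)$ forms, and Soraggi [So] for certain $(0,2)$ forms. On the spaces themselves the global results have been negative. Dineen [D] showed that the first Cousin problem need not be solvable when there is no continuous norm. In 1983 Meise and Vogt [MV] showed that solvability of $\bar\partial$ forces the stronger property (DN), recalled below.

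Our aim is to prove that (DN) is also sufficient. To our knowledge this had remained open, and solvability for all smooth closed $(0,1)$ forms was not known on any infinite dimensional nuclear Fréchet space.

More is known in Banach spaces. Lempert solved the equation for $(0,1)$ forms in $\ell^1$ [L1,2]. He also proved that $H^q(\Omega,\mathcal O)=0$, $q\ge1$, for pseudoconvex $\Omega$ in spaces with an unconditional basis [L2], and Patyi [P2] extended this to spaces with a Schauder basis. In $\ell^2$, weak solutions with respect to a Gaussian measure are constructed in [WYZ]. In all of this a single norm governs the data. On a Fréchet space the norm in which a form can be estimated varies from point to point, and also with the number of derivatives taken.

A Fréchet space has *property* (DN) if it has a continuous norm $\|\ \|$ such that every continuous seminorm $\alpha$ satisfies $\alpha^2\le\|\ \|\,\beta$ for some continuous seminorm $\beta$. By Vogt's theorem [V], a nuclear Fréchet space has (DN) if and only if it is isomorphic to a closed subspace of the space $s$ of rapidly decreasing sequences. The three spaces above have (DN), while $C^\infty(\mathbb R)$ and the space of holomorphic functions on a disc do not. All vector spaces will be complex, and $H^{p,q}$ will denote the Dolbeault groups of $C^\infty$ forms.

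**Theorem 0.1.** *For a nuclear Fréchet space $E$ the following are equivalent.*

(a) $H^{0,1}(E)=0$.

(b) $H^1(E,\mathcal O)=0$.

(c) *$H^{p,q}(U)=0$ and $H^q(U,\mathcal O)=0$ for every convex open $U\subset E$ and all $p\ge0$, $q\ge1$.*

(d) *$E$ has property* (DN).

The new implication is (d)$\Rightarrow$(c). It needs no basis or approximation property, and it comes from a more general result. An open set is *pseudoconvex* if its intersections with finite dimensional subspaces are.

**Theorem 0.2.** *Let $\Omega\subset s$ be a pseudoconvex open set, $E\subset s$ a closed subspace, and $M=E\cap\Omega$. Then $H^{p,q}(M)=0$ and $H^q(M,\mathcal O)=0$ for $p\ge0$, $q\ge1$.*

This covers all pseudoconvex open sets in complemented subspaces of $s$, for instance in $C^\infty(S^1)$, $\mathcal S(\mathbb R^n)$ and $\mathcal O(\mathbb C^n)$. For uncomplemented $E$ we make no claim about pseudoconvex sets that are not of the form $E\cap\Omega$.

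In Banach spaces the Dolbeault isomorphism can fail for smooth forms [P1], although a real analytic version holds in many of them [Si]. Here the smooth version is true.

**Theorem 0.3.** *If $X$ is a separable metrizable complex manifold modeled on nuclear Fréchet spaces with* (DN)*, then $H^{0,q}(X)\approx H^q(X,\mathcal O)$ for all $q$.*

An example is the manifold $C^\infty(\Sigma,Y)$ of smooth maps from a compact manifold $\Sigma$ to a finite dimensional complex manifold $Y$, see [L4].

**Theorem 0.4.** *If $Y$ is Stein, then $X=C^\infty(\Sigma,Y)$ satisfies $H^{p,q}(X)=0$ and $H^q(X,\mathcal O)=0$ for $p\ge0$, $q\ge1$. Holomorphic line bundles on $X$ are classified by $H^2(X,\mathbb Z)$.*

The proofs rest on a holomorphic action of $\mathbb C^*$ on $s$ that shifts the scale of norms. Pulled back by the action to a suitable pseudoconvex set, an arbitrary form becomes bounded in one fixed Hilbert norm. There we solve the equation, and we come back by taking the constant term at infinity along each orbit. Pulling back along orbits and normalizing at infinity is a device used by Lempert and Zhang [LZ, Proposition 3.1], for translations of loops. Plurisubharmonic domination, which supplies the pseudoconvex set, is a notion of Lempert [L3]. Combining Hörmander's estimate with Gaussian measures is Raboin's method [R].

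Section 1 sets up notation. In Section 2 we prove plurisubharmonic domination in $s$, and in Section 3 we treat forms that are controlled by one norm. The two are combined in Section 4 to solve the equation for $(0,1)$ forms in $s$. Section 5 passes to subspaces and to higher degrees, and Section 6 derives the four theorems above.

## 1. The space $s$

Put $\nu_j=\lceil\log(j+1)\rceil$ for $j\ge1$. The space $s$ consists of the sequences $x=(x_j)$ for which all the norms
$$\|x\|_t=\Big(\sum_j e^{2t\nu_j}|x_j|^2\Big)^{1/2},\qquad t\in\mathbb R,$$
are finite. Its bounded subsets are relatively compact. Since
$$\|x\|_{t-a}\le e^{-a}\|x\|_t,\qquad a\ge0,\tag{1.1}$$
the balls $B_t=\{\|x\|_t<1\}$ form a basis of neighborhoods of $0$. Let $\pi_j:s\to\mathbb C^j\subset s$ be the projection on the first $j$ coordinates, with $\pi_0=0$. The map $(\lambda,x)\mapsto T_\lambda x=(\lambda^{\nu_j}x_j)$ is holomorphic on $\mathbb C\times s$, and
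$$T_\lambda T_\mu=T_{\lambda\mu},\qquad \|T_\lambda x\|_t=\|x\|_{t+\log|\lambda|}\quad(\lambda\ne0).\tag{1.2}$$

For open $D\subset s$ set
$$D[t]=\{x:\ x+cB_t\subset D\text{ for some }c>1\}.$$
This set is open for the norm $\|\ \|_t$. If $x+B_t\subset D$, then $x\in D[t']$ for all $t'>t$. Hence $D[t']$ contains the closure of $D[t]$, and $\bigcup_tD[t]=D$. If $D$ is pseudoconvex, so is $D[t]$. Indeed, for a finite dimensional subspace $V$, the set $V\cap D[t]$ is the increasing union, as $c\downarrow1$, of the interiors in $V$ of $\bigcap_{y\in cB_t}V\cap(D-y)$.

A function is $C^r$ if its iterated real directional derivatives of order $\le r$ exist and are jointly continuous in the point and the directions. Let $E\subset s$ be a closed subspace and $U\subset E$ open. A $(0,q)$ form of class $C^r$ on $U$ is a $C^r$ function $f(x;\xi_1,\dots,\xi_q)$ on $U\times E^q$ that is alternating and conjugate linear in the $\xi_i$. Its $k$-th derivative in $x$ is a real $(k+q)$-linear form $d^kf(x)$. For finite $r$ put
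$$|f(x)|_{r,t}=\max_{k\le r}\ \sup\{|d^kf(x;\xi_1,\dots,\xi_{k+q})|:\ \xi_i\in E\cap B_t\}\in[0,\infty].$$
This decreases as $t$ grows. By continuity of $d^kf$ at $(x;0,\dots,0)$, every point has a neighborhood on which $|f|_{r,t}$ is bounded for some $t$. If $q\ge1$, increasing $t$ makes the bound $1$.

We call a $C^r$ form *$(r,t)$-bounded* if $|f|_{r,t}$ is bounded on $U\cap RB_t$ for each $R<\infty$. It is then $(r,t')$-bounded for all $t'\ge t$.

Fix a smooth $\chi:\mathbb R\to[0,1]$, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[3/4,\infty)$. Suppose each point $x$ of an open $D\subset s$ is assigned a ball $x+B_{t(x)}\subset D$. Select countably many, $x^i+B_{t_i}$, so that the balls $x^i+\frac12B_{t_i}$ cover $D$. Then
$$\rho_i=\beta_i\prod_{j<i}(1-\beta_j),\qquad \beta_i(x)=\chi(\|x-x^i\|_{t_i}^2),\tag{1.3}$$
is a locally finite smooth partition of unity on $D$. Moreover $|\rho_i|_{r,t}$ is bounded when $t\ge t_1,\dots,t_i$.

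A function is *plurisubharmonic* if it is upper semicontinuous and subharmonic on complex lines. Its composition with a holomorphic map defined on a finite dimensional domain is again plurisubharmonic. To see this, approximate a holomorphic disc by its Taylor polynomials, which take values in finite dimensional subspaces, and pass to the limit in the submean value inequality by Fatou's lemma.

## 2. Plurisubharmonic domination

This section proves the following analog of the Banach space theorems in [L3, P2].

**Theorem 2.1.** *If $\Omega\subset s$ is pseudoconvex and $u:\Omega\to\mathbb R$ is locally bounded above, there is a plurisubharmonic $\psi:\Omega\to[0,\infty)$ with $\psi\ge u$.*

We need three lemmas.

**Lemma 2.2.** *Let $\psi:s\to\mathbb R$ be continuous and plurisubharmonic, and let $\sigma:\Omega\to\mathbb R$ be plurisubharmonic. Then $x\mapsto\max\{\psi(T_\lambda x):|\lambda|\le e^{\sigma(x)}\}$ is plurisubharmonic on $\Omega$. It is continuous if $\sigma$ is.*

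*Proof.* The function $\Psi(a,x)=\max_{|\lambda|\le1}\psi(T_{\lambda e^a}x)$ is continuous on $\mathbb R\times s$ and increasing in $a$. So $\Psi(\sigma(x),x)$ is upper semicontinuous, and continuous if $\sigma$ is.

Let $x(\zeta)$, $|\zeta|\le1$, be an affine disc in $\Omega$. Choose polynomials $g_k$ whose real parts decrease to $\sigma(x(\zeta))$ on $|\zeta|=1$. Then $\sigma(x(0))\le\operatorname{Re}g_k(0)$, and
$$\Psi(\operatorname{Re}g_k(\zeta),x(\zeta))=\max_{|\lambda|\le1}\psi\big(T_{\lambda e^{g_k(\zeta)}}x(\zeta)\big)$$
is subharmonic. Its mean over the unit circle is therefore at least $\Psi(\sigma(x(0)),x(0))$. Let $k\to\infty$. ∎

**Lemma 2.3.** *Let $\phi:\Omega\to[0,\infty)$ be plurisubharmonic, and let $\psi_1,\psi_2,\ldots:s\to\mathbb R$ be continuous and plurisubharmonic. There is a plurisubharmonic $\psi:\Omega\to[0,\infty)$, continuous if $\phi$ is, such that $\psi\ge\psi_n$ wherever $\phi\ge n-1$.*

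*Proof.* Choose $t_n,C_n\ge0$ with $\psi_n\le C_n$ on $B_{t_n}$, and then $m_n>t_n+C_n+\log n$. By Lemma 2.2 the functions
$$\tilde\psi_n(x)=\sigma_n(x)+\max_{|\lambda|\le e^{\sigma_n(x)}}\psi_n(T_\lambda x),\qquad \sigma_n=m_n(\phi-n+1),$$
are plurisubharmonic. Where $\phi\ge n-1$ we have $\sigma_n\ge0$, and so $\tilde\psi_n\ge\psi_n$.

If $\phi(x)\le n-2$ and $\|x\|_0\le n$, then $\sigma_n(x)\le-m_n$. By (1.1) and (1.2), each $\lambda$ in the maximum then satisfies $\|T_\lambda x\|_{t_n}\le ne^{t_n-m_n}<1$, whence $\tilde\psi_n(x)\le C_n-m_n<0$. Thus $\psi=\max(0,\tilde\psi_1,\tilde\psi_2,\dots)$ is locally a finite maximum, and it has the required properties. ∎

**Lemma 2.4.** *If $\Omega$ is pseudoconvex, then $\phi(x)=\inf\{t\ge0:x\in\Omega[t]\}$ is plurisubharmonic on $\Omega$.*

*Proof.* Since the $\Omega[t]$ are open, $\phi$ is upper semicontinuous. Let $x(\zeta)$, $|\zeta|\le1$, be an affine disc in $\Omega$, and $g$ a polynomial with $\phi(x(\zeta))<\operatorname{Re}g(\zeta)$ on $|\zeta|=1$. We must show $\phi(x(0))\le\operatorname{Re}g(0)$. By (1.2),
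$$x(\zeta)+T_{e^{-g(\zeta)}}B_0\subset\Omega,\qquad|\zeta|=1.$$
Given $y\in B_0$, write $y=y'+y''$ with $y'=\pi_Ny$. Take $N$ so large that $y'+T_{e^{g(\zeta)-g(0)}}y''\in B_0$ for $|\zeta|\le1$. The discs
$$\zeta\mapsto x(\zeta)+\varepsilon\big(T_{e^{-g(\zeta)}}y'+T_{e^{-g(0)}}y''\big),\qquad0\le\varepsilon\le1,$$
lie in one finite dimensional subspace. Their boundaries are in $\Omega$, as is the whole disc for $\varepsilon=0$. By the continuity principle all of them lie in $\Omega$. Taking $\varepsilon=1$ and $\zeta=0$, and varying $y$, we get $x(0)+B_{\operatorname{Re}g(0)}\subset\Omega$. As $\operatorname{Re}g(0)>0$, this gives the inequality. ∎

*Proof of Theorem 2.1.* First let $\Omega=s$. Call $A\subset s$ *good* if some continuous plurisubharmonic function on $s$ is $\ge u$ on $A$. Lemma 2.3, with $\phi=\|\ \|_k$, shows that $A$ is good provided $A\cap\{\|x\|_k\le n\}$ is good for every $n$.

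If $s$ were not good, we could therefore choose $n_1,n_2,\dots$ successively so that none of the sets
$$A_k=\{x:\|x\|_1\le n_1,\dots,\|x\|_k\le n_k\}$$
is good. In particular $u$ would be unbounded above on each, and there would be $x^k\in A_k$ with $u(x^k)>k$. The sequence $x^k$ is bounded in $s$, so it has a convergent subsequence. This contradicts the local boundedness of $u$. Hence $s$ is good.

For general $\Omega$, the function equal to $u$ on $\overline{\Omega[n]}\subset\Omega$ and to $0$ elsewhere is locally bounded above on $s$. Dominate it by a continuous plurisubharmonic $\psi_n$, and apply Lemma 2.3 with the $\phi$ of Lemma 2.4. If $n-1\le\phi(x)<n$, then $x\in\Omega[n]$, and so $\psi(x)\ge\psi_n(x)\ge u(x)$. ∎

## 3. Forms controlled by one norm

In this section $Z$ stands for $s$ or $\mathbb C\times s$. In the second case the extra coordinate is given the exponent $\nu_0=1$, and the notation of Section 1 carries over. We fix a pseudoconvex open $D\subset Z$, a closed subspace $E\subset Z$, and $t\in\mathbb R$.

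**Proposition 3.1.** *Let $q\ge1$ and $2\le r<\infty$. If $f$ is a closed $(r,t)$-bounded $(0,q)$ form on $E\cap D$, there is an $(r-1,t+2)$-bounded form $u$ on $E\cap D[t]$ with $\bar\partial u=f$.*

**Proposition 3.2.** *If $h\in\mathcal O(E\cap D)$ is $(0,t)$-bounded, there is an $H\in\mathcal O(D[t])$ that agrees with $h$ on $E\cap D[t]$.*

For $q=1$ the first is a variant of Raboin's theorem [R]. We shall use two finite dimensional results, in which $\varphi$ is plurisubharmonic on a pseudoconvex open $W\subset\mathbb C^N$ and the integrals are with respect to Lebesgue measure.

*Hörmander's theorem* [H, §2.2]. If $f$ is a closed $(0,q)$ form on $W$, $q\ge1$, then $\bar\partial v=f$ has a weak solution with
$$\int_W|v|^2e^{-\varphi-|z|^2}\le\int_W|f|^2e^{-\varphi-|z|^2},$$
provided the right side is finite. Here $|f|^2=\sum|f_J|^2$, summed over increasing multiindices.

*The Ohsawa–Takegoshi theorem* [OT], in the form [B, Theorem 1]. If $|z_1|<1$ on $W$ and $W'=W\cap\{z_1=0\}$, then any $h\in\mathcal O(W')$ has an extension $F\in\mathcal O(W)$ with
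$$\int_W|F|^2e^{-\varphi}\le\pi\int_{W'}|h|^2e^{-\varphi}.$$

Our first task is to turn such estimates into pointwise ones that do not depend on the dimension. Let $V\subset Z$ be a finite dimensional subspace with a Hermitian norm $|\ |\ge\|\ \|_{t+2}$ and an orthonormal basis $e_i$. Let $\gamma$ be the probability measure on $V$ with density proportional to $e^{-|x|^2}$. The Hilbert–Schmidt norm of the inclusion $(V,|\ |)\to(Z,\|\ \|_t)$ is at most that of $(Z,\|\ \|_{t+2})\to(Z,\|\ \|_t)$. Therefore
$$\int\|x\|_t^2\,d\gamma=\sum_i\|e_i\|_t^2\le\sum_je^{-4\nu_j}<\frac14.\tag{3.1}$$
So $\gamma\{\|x\|_t^2\le1/2\}\ge1/2$, and $d\mu=a\chi(\|y\|_t^2)\,d\gamma(y)$ is a probability measure for some $a\le2$. For $g\in L^2_{\rm loc}(V\cap D)$ put
$$Sg(x)=\int g(x+y)\,d\mu(y),\qquad x\in V\cap D[t].$$
As $\mu$ is invariant under $y\mapsto e^{i\vartheta}y$, we have $Sg=g$ for holomorphic $g$.

**Lemma 3.3.** *The function $Sg$ is smooth. With $C_k$ depending only on $k$, and for $|\xi_i|\le1$,*
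$$|d^kSg(x;\xi_1,\dots,\xi_k)|\le C_ke^{2|x|^2}\Big(\int_{V\cap(x+B_t)}|g|^2d\gamma\Big)^{1/2}.$$

*Proof.* We have $Sg(x)=\int g(y)\kappa(x,y)\,d\gamma(y)$, where
$$\kappa(x,y)=a\chi(\|y-x\|_t^2)\,e^{|y|^2-|y-x|^2}.$$
The derivative of $\kappa$ in $x$ along $\xi_1,\dots,\xi_k$ vanishes unless $y\in x+B_t$. Since $\|\xi_i\|_t\le1$, it is bounded by
$$C_k'\prod_i\big(1+|\langle y-x,\xi_i\rangle|\big)\,e^{|y|^2-|y-x|^2}.$$
Now $e^{2|y|^2-2|y-x|^2}d\gamma(y)$ is $e^{2|x|^2}$ times the translate of $\gamma$ by $2x$. The moments of $\langle y,\xi_i\rangle$ under $\gamma$ have bounds independent of $V$. By Hölder's inequality the derivative therefore has $L^2(\gamma)$ norm at most $C_k''(1+|x|)^ke^{|x|^2}$. The Cauchy–Schwarz inequality completes the proof. ∎

**Lemma 3.4.** *Let $V_1\subset V_2\subset\cdots$ be finite dimensional subspaces of $E$ with dense union, and let $Q_N:E\to V_N$ be the orthogonal projections for $\|\ \|_{t+2}$. Let $r\ge1$, and let $u_N$ be forms of a fixed degree on $V_N\cap D[t]$ that are $(r,t+2)$-bounded uniformly in $N$. Then a subsequence of $Q_N^*u_N$ converges pointwise on $E\cap D[t]$, together with its derivatives of order $<r$, to an $(r-1,t+2)$-bounded form.*

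*Proof.* All metric notions here refer to $\|\ \|_{t+2}$. The $Q_N$ are contractions that converge pointwise to the identity. So each point of $E\cap D[t]$ is the center of a ball on which $Q_N^*u_N$ is defined for large $N$. For $x$ in this ball, bounded $\xi_i$ and $k<r$, the functions $d^k(Q_N^*u_N)(x;\xi_1,\xi_2,\dots)$ are uniformly bounded and uniformly Lipschitz.

Since $E$ is separable, a diagonal subsequence converges everywhere, and uniformly on compact sets. The limits are continuous, are the successive derivatives of the first of them, and inherit the bounds. ∎

*Proof of Proposition 3.1.* Choose a convex increasing function $\theta$ with $|f(x)|_{r,t}\le e^{\theta(\|x\|_t)}$, and put $\varphi(x)=2\theta(\|x\|_t)$. Let $V\subset E$ be finite dimensional, with $|\ |=\|\ \|_{t+2}$. By (3.1) the coefficients of $f|V$ satisfy
$$\sum_J|f_J|^2\le|f|_{0,t}^2\Big(\sum_i\|e_i\|_t^2\Big)^q\le e^\varphi.$$
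Hörmander's theorem gives $v$ on $V\cap D$ with $\bar\partial v=f|V$ and $\int|v|^2e^{-\varphi}d\gamma\le1$. Applying $S$ to the coefficients, we obtain $\bar\partial Sv=Sf$.

To recover $f$ from $Sf$, let $\iota_yf$ be the $(0,q-1)$ form obtained by inserting $y\in V$ as the first argument. Since $f$ is closed, $(\bar\partial\iota_yf)(x+\zeta y)=\partial f(x+\zeta y)/\partial\bar\zeta$. Apply the Cauchy–Pompeiu formula to $\zeta\mapsto f(x+\zeta y)$ on the unit disc, and integrate in $y$ against $\mu$. The result is $f=Sf+\bar\partial Kf$ on $V\cap D[t]$, where
$$Kf(x)=-\frac1\pi\int\!\!\int_{|\zeta|<1}(\iota_yf)(x+\zeta y)\,\frac{dA(\zeta)}{\zeta}\,d\mu(y)$$
and $dA$ is area measure. As $\mu$ is supported in $B_t$, we have $|Kf(x)|_{r,t}\le2e^{\theta(\|x\|_t+1)}$.

Thus $u_V=Sv+Kf$ solves $\bar\partial u_V=f|V$. For unit vectors $\eta_i$ the function $g=v(\,\cdot\,;\eta_1,\dots,\eta_{q-1})$ satisfies $|g|\le|v|$. So Lemma 3.3 yields
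$$|u_V(x)|_{r,t+2}\le C\exp\big(2\|x\|_{t+2}^2+\theta(\|x\|_t+1)\big),$$
with $C$ independent of $V$. Let $u$ be a limit furnished by Lemma 3.4. Since $f$ is continuous for $\|\ \|_t$, we have $\bar\partial Q_N^*u_{V_N}=Q_N^*f\to f$, and therefore $\bar\partial u=f$. ∎

*Proof of Proposition 3.2.* Choose $\theta$ and $\varphi$ as above, now with $|h|^2\le e^\varphi$. Let $V\subset Z$ be finite dimensional, and let $\gamma$ be the Gaussian measure of $\|\ \|_{t+2}$ on $V$. Put $V'=V\cap E$, let $V''$ be its orthogonal complement in $V$ for this norm, and write $x=x'+x''$ accordingly. The set
$$W=\{(w,x',x''):\ |w|<1,\ x'+wx''\in D\}$$
is pseudoconvex, and its slice $w=0$ is $(V'\cap D)\times V''$. The Ohsawa–Takegoshi theorem gives $F\in\mathcal O(W)$ with $F(0,x',x'')=h(x')$ and
$$\int_W|F|^2e^{-\varphi(x'+wx'')}\,d\gamma(x)\,dA(w)\le\pi.\tag{3.2}$$
For $x\in V\cap D$ and $0<c<1$ set
$$H_V(x)=\frac1{2\pi i}\int_{|w|=c}F(w,x',x''/w)\,\frac{dw}w.$$
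This is holomorphic in $x$, independent of $c$, and equal to $h$ on $V'\cap D$.

Let $I(c)$ be the integral of $(|H_V|^2e^{-\varphi})(x'+cx'')$ against $\gamma$, over the set where $x'+cx''\in D$. Note that $H_V(x'+cx'')$ is the mean over $\vartheta$ of $F(ce^{i\vartheta},x',e^{-i\vartheta}x'')$, and that $\gamma$ is invariant under rotation of $x''$. By the Cauchy–Schwarz inequality and (3.2), it follows that $\int_0^1I(c)\,2c\,dc\le1$. So $I(c)\le2$ for some $c\in[1/2,1)$.

This $I(c)$ is the integral of $|H_V|^2e^{-\varphi}$ over $V\cap D$ against the Gaussian measure of the norm $|x|=\|x'+x''/c\|_{t+2}$. That norm lies between $\|x\|_{t+2}$ and $2\|x\|_{t+2}$. Lemma 3.3 for this norm, together with $SH_V=H_V$, shows that the $H_V$ are $(1,t+2)$-bounded on $V\cap D[t]$, uniformly in $V$.

Take increasing $V_N$ such that $\bigcup V_N$ is dense in $Z$ and $\bigcup V_N\cap E$ is dense in $E$. Apply Lemma 3.4 with $Z$ in place of $E$. The limit $H$ is holomorphic on $D[t]$. It agrees with $h$ on each $V_N\cap E\cap D[t]$, hence on $E\cap D[t]$. ∎

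## 4. Constant terms at infinity

We now dispense with boundedness, at first for $(0,1)$ forms in $s$.

**Theorem 4.1.** *If $f$ is a closed $(0,1)$ form of class $C^2$ on a pseudoconvex open $\Omega\subset s$, then $f=\bar\partial u$ for some $u\in C^1(\Omega)$.*

*Proof.* The least integer $t\ge0$ for which $x+B_t\subset\Omega$ and $|f(x)|_{2,t}\le1$ is a locally bounded function of $x\in\Omega$. By Theorem 2.1 there is a plurisubharmonic $\psi\ge0$ with
$$x+B_{\psi(x)}\subset\Omega,\qquad|f(x)|_{2,\psi(x)}\le1,\qquad x\in\Omega.\tag{4.1}$$
Define $P:\mathbb C^*\times s\to s$ by $P(z,y)=T_{1/z}y$, and consider the open set
$$D=\{(z,y)\in P^{-1}\Omega:\ \psi(P(z,y))+1-\log|z|<0\}\subset\mathbb C\times s.$$

(a) *$D$ is pseudoconvex.* Suppose $(z_k,y_k)\in D$ converge to $(z,y)$. Then $|z|\ge e$, and by (4.1) $P(z_k,y_k)+B_{\log|z|}\subset\Omega$ for large $k$. Hence $P(z,y)\in\Omega$. So the function defining $D$ is plurisubharmonic in a neighborhood of $\overline D$. The finite dimensional sections of $D$ are therefore pseudoconvex near each boundary point, hence pseudoconvex.

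(b) *$P^*f$ is $(2,0)$-bounded on $D$.* Fix $(z,y)\in D$ and put $\tau=\log|z|-1$. For $\nu\ge1$ and $0\le k\le3$,
$$e^{\tau\nu}\Big|\frac{d^k}{dz^k}z^{-\nu}\Big|\le(\nu+3)^3e^{-\nu}\le C.$$
So the derivatives of $P$ at $(z,y)$ of orders $1,2,3$, as multilinear maps from $\|\ \|_0$ to $\|\ \|_\tau$, have norm at most $C'(1+\|y\|_0)$. Since $\tau>\psi(P(z,y))$, (4.1) gives $|f(P(z,y))|_{2,\tau}\le1$. By the chain rule,
$$|P^*f(z,y)|_{2,0}\le C''(1+\|y\|_0)^3$$
with an absolute constant $C''$.

Proposition 3.1 now provides $v\in C^1(D[0])$ with $\bar\partial v=P^*f$.

(c) *Each $x^0\in\Omega$ has a neighborhood $U$, and there is an $R_0$, such that $(z,T_zx)\in D[0]$ for $x\in U$ and $|z|>R_0$.* Indeed,
$$P(z+\zeta,T_zx+y)=T_{z/(z+\zeta)}x+T_{1/(z+\zeta)}y.$$
By (1.1) and (1.2) this tends to $x^0$ in $s$ as $z\to\infty$ and $x\to x^0$, uniformly for $\|(\zeta,y)\|_0<2$. As $\psi$ is bounded near $x^0$, the claim follows.

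On $\{|z|>R_0\}\times U$ put $w(z,x)=v(z,T_zx)$. Since $P(z,T_zx)=x$, the form $\bar\partial w$ is the pullback of $f$ by $(z,x)\mapsto x$. In other words, $w$ is holomorphic in $z$, and $\bar\partial_xw=f$. The constant term of its Laurent series at infinity,
$$u(x)=\frac1{2\pi}\int_0^{2\pi}v\big(Re^{i\vartheta},T_{Re^{i\vartheta}}x\big)\,d\vartheta,\qquad R\text{ large},$$
does not depend on $R$, and so is defined on all of $\Omega$. Locally one $R$ serves for all $x$. Hence $u\in C^1(\Omega)$ and $\bar\partial u=f$. ∎

**Corollary 4.2.** *Suppose a pseudoconvex $\Omega\subset s$ is the union of open sets $G_1\subset G_2\subset\cdots$, and $H_n\in\mathcal O(G_n)$. Then there are $g_n\in\mathcal O(G_n)$ with $g_{n+1}-g_n=H_n$ on $G_n$.*

*Proof.* The functions $H_{mn}=-H_{nm}=\sum_{m\le j<n}H_j$, $m\le n$, form a cocycle of the cover $\{G_n\}$. A partition of unity gives $a_n\in C^\infty(G_n)$ with $a_{n+1}-a_n=H_n$. The forms $\bar\partial a_n$ patch to a closed form on $\Omega$, which equals $\bar\partial u$ by Theorem 4.1. Take $g_n=a_n-u$. ∎

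## 5. Subspaces and higher degrees

Let $\Omega\subset s$ be pseudoconvex, $E\subset s$ a closed subspace, and $M=E\cap\Omega$. We shall prove

**Theorem 5.1.** *$H^{0,q}(M)=0$ for $q\ge1$.*

The action $T$ need not preserve $E$. We get around this by extending to $s$ only the differences of partial solutions. We begin with finite regularity.

**Proposition 5.2.** *If $q\ge1$ and $4\le r<\infty$, every closed $(0,q)$ form $f$ of class $C^r$ on $M$ equals $\bar\partial u$ for some $u$ of class $C^{r-3}$.*

*Proof.* The least integer $t\ge0$ with $|f(x)|_{r,t}\le1$, extended by zero to $\Omega\setminus E$, is locally bounded on $\Omega$. Dominate it by a plurisubharmonic $\psi$. The sets $D_n=\{\psi<n\}$ are pseudoconvex, and $|f|_{r,n}\le1$ on $E\cap D_n$.

By Proposition 3.1 there are $(r-1,n+2)$-bounded solutions of $\bar\partial u_n=f$ on $E\cap D_n[n]$. On this set $h_n=u_{n+1}-u_n$ is closed and $(r-1,n+3)$-bounded. By (1.1), $B_n+B_{n+3}\subset B_{n-1}$, whence
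$$G_n:=D_n[n-1]\subset(D_n[n])[n+3].$$
Both $G_n$ and $G_n'=D_n[n-2]$ increase to $\Omega$, and $\overline{G_n'}\subset G_n$.

Let $q=1$. Proposition 3.2 gives $H_n\in\mathcal O(G_n)$ equal to $h_n$ on $E\cap G_n$. With $g_n$ as in Corollary 4.2, the functions $u_n-g_n$ on $E\cap G_n$ patch to a solution.

Let $q\ge2$. Proposition 3.1 gives forms $v_n$ of class $C^{r-2}$ on $E\cap G_n$ with $\bar\partial v_n=h_n$. Take $\chi_n\in C^\infty(s)$ supported in $G_n$ and equal to $1$ on $G_n'$, and extend $\chi_nv_n$ by zero. The forms $u_n-\sum_{j<n}\bar\partial(\chi_jv_j)$ on $E\cap G_n'$ patch to a solution. ∎

A smooth form need not have all its derivatives controlled by one norm, even locally. To reach $C^\infty$ solutions we use an approximation in which the error is measured in the fixed norm $\|\ \|_0$.

**Lemma 5.3.** *Let $v$ be a $(0,q)$ form of class $C^r$ on $E$, where $q\ge0$ and $2\le r<\infty$. For every $\varepsilon>0$ there is a smooth $(0,q)$ form $w$ on $E$ with $|v-w|_{r-2,0}\le\varepsilon$ everywhere.*

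*Proof.* (a) Given $x\in E$, choose $t\ge0$ so that $|v|_{r,t}$ is bounded on $E\cap(x+B_t)$. The derivatives of order $<r$ are Lipschitz there. So $v$ extends, as a $C^{r-1}$ form, to the corresponding ball in the completion of $(E,\|\ \|_t)$. Pull it back by the orthogonal projection of $(s,\|\ \|_t)$ to this completion. We obtain a form on $x+B_t$ that restricts to $v$ and has $|\ |_{r-1,t}$ bounded. For $x\notin E$ take the zero form on a ball that misses $E$.

Multiplying by the partition of unity (1.3), we get $C^{r-1}$ forms $a^1,a^2,\dots$ on $s$ with locally finite supports, whose sum restricts to $v$. For each $i$ there is a $t$ such that $|a^i|_{r-1,t}$ is bounded on $s$.

(b) Fix $i$ and write $a=a^i$. Let $a_j$ be the convolution of $a|\mathbb C^j$ with the product of $2j$ copies of a fixed smooth probability density on $[-1,1]$, each rescaled to $[-\delta j^{-L},\delta j^{-L}]$. On $\mathbb C^j$ we have $\|\ \|_t\le(e(j+1))^t\|\ \|_0$ for $t\ge0$. So the Euclidean $C^{r-1}$ norms of $a|\mathbb C^j$ grow at most polynomially in $j$. If $L$ is large and then $\delta$ is small, all the mollifiers are therefore supported in $B_i$, and
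$$|a_j-a|_{r-2,0}\le2^{-i-2}j^{-2}\varepsilon\quad\text{as forms on }\mathbb C^j.\tag{5.1}$$
Differentiating the mollifiers shows that for each $k$ the numbers $A_{jk}=\sup|a_j|_{k,0}$ also grow at most polynomially in $j$. Define
$$b^i=\pi_0^*a+\sum_{j\ge1}(\pi_j^*a_j-\pi_{j-1}^*a_j).$$
Evaluated at $(x;\xi^1,\dots,\xi^{k+q})$, the $k$-th derivative of the $j$-th term is the difference of two values of $d^ka_j$. Their arguments differ only in the $j$-th coordinates. If $\|\xi^l\|_0\le R$, with $R\ge1$, this difference is at most
$$A_{j,k+1}R^{k+q}\Big(|x_j|+\sum_l|\xi_j^l|\Big).$$
Hence the series and all its derived series converge locally uniformly, and $b^i$ is smooth on $s$. Since $a=\pi_0^*a+\sum_j(\pi_j^*a-\pi_{j-1}^*a)$, (5.1) gives $|a^i-b^i|_{r-2,0}\le2^{-i}\varepsilon$.

(c) It remains to see that $\sum_ib^i$ is locally finite, for then its restriction to $E$ will serve as $w$. Given $x\in s$, the set $K=\{x,\pi_0x,\pi_1x,\dots\}$ is compact. So for some $t$ the set $K+2B_t$ meets only finitely many of the supports of the $a^i$. If $b^i(y)\ne0$, then $\pi_jy\in\operatorname{supp}a^i+B_i$ for some $j$. For $y\in x+B_t$ and $i\ge t$ this forces $\operatorname{supp}a^i$ to meet $K+2B_t$. Thus only finitely many $b^i$ are nonzero on $x+B_t$. ∎

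*Proof of Theorem 5.1.* Let $f$ be smooth and closed. Proposition 5.2 gives solutions of $\bar\partial u_m=f$ of class $C^{m+6}$, for $m=1,2,\dots$. If $q=1$, each $u_1-u_m$ is holomorphic, and so $u_1$ is smooth.

If $q\ge2$, the same proposition gives $v_m$ of class $C^{m+3}$ with $\bar\partial v_m=u_{m+1}-u_m$. Multiply $v_m$ by a smooth function on $s$ that is supported in $\Omega$ and equals $1$ on $\Omega[m]$, and apply Lemma 5.3. This yields smooth forms $w_m$ on $E$ with $|v_m-w_m|_{m+1,0}\le2^{-m}$ on $E\cap\Omega[m]$. Put
$$u=u_1+\sum_{m\ge1}\bar\partial(v_m-w_m)=u_n-\sum_{m<n}\bar\partial w_m+\sum_{m\ge n}\bar\partial(v_m-w_m).$$
On $E\cap\Omega[n]$ the last series converges together with its derivatives of order $\le n$, and its terms are closed. Since $n$ is arbitrary, $u$ is smooth on $M$ and $\bar\partial u=f$. ∎

## 6. Synthesis

We can now prove the theorems of the Introduction.

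*Proof of Theorem 0.3.* By [V], each model space is a closed subspace $E\subset s$. Theorem 5.1, applied to the sets $E\cap(x+B_t)$, shows that the sheaves of smooth $(0,q)$ forms resolve $\mathcal O$. Construction (1.3), carried out with coordinate balls whose closures in $X$ lie within their charts, gives smooth partitions of unity on $X$. So the resolution is fine, and it computes $H^q(X,\mathcal O)$. ∎

*Proof of Theorem 0.2.* Theorems 5.1 and 0.3 settle $H^{0,q}(M)$ and $H^q(M,\mathcal O)$. A smooth closed $(p,q)$ form amounts to a smooth family $f_\xi$ of closed $(0,q)$ forms on $M$, complex multilinear and alternating in $\xi=(\xi_1,\dots,\xi_p)\in E^p$. Being holomorphic in $\xi$, the family defines a closed $(0,q)$ form on
$$M\times E^p=E^{p+1}\cap(\Omega\times s^p).$$
As $s^{p+1}\approx s$, Theorem 5.1 shows that this form is exact. Restricting a primitive to the slices $M\times\{\xi\}$ gives a smooth family $u_\xi$ with $\bar\partial u_\xi=f_\xi$. The family
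$$\frac{\partial^p}{\partial\lambda_1\cdots\partial\lambda_p}\Big|_{\lambda=0}u_{(\lambda_1\xi_1,\dots,\lambda_p\xi_p)}$$
solves the same equation and is complex multilinear in $\xi$. Its antisymmetrization is, up to sign, the required $(p,q-1)$ form. ∎

*Proof of Theorem 0.4.* We may assume $\dim\Sigma>0$. Embed $Y$ as a closed submanifold of some $\mathbb C^N$. By the Docquier–Grauert theorem, $Y$ is a holomorphic retract of a pseudoconvex neighborhood $W\subset\mathbb C^N$, see [F, Chapters 2, 3]. Composition with the retraction makes $X$ a holomorphic retract of $C^\infty(\Sigma,W)$.

The latter is open in $C^\infty(\Sigma,\mathbb C^N)\approx s$. It is the intersection of the preimages of $W$ under the evaluation maps, and so it is pseudoconvex. By Theorem 0.2 its cohomology vanishes, and hence so does that of its retract $X$. The exponential sequence now gives $H^1(X,\mathcal O^*)\approx H^2(X,\mathbb Z)$. ∎

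*Proof of Theorem 0.1.* Assume (d), so that $E$ is a closed subspace of $s$. Let $U\subset E$ be convex and open. After a translation, $U\supset E\cap B_t$ for some $t$. Then
$$\Omega=\bigcup_{0\le a<1}\big(aU+(1-a)B_t\big)$$
is convex and open in $s$, and $E\cap\Omega=U$. So (c) follows from Theorem 0.2. Clearly (c) implies (a) and (b).

The necessity of (DN) is the result of [MV]; we include a proof that covers both (a) and (b). Write $E=\mathbb C\times F$. Choose continuous seminorms $\alpha_1\le\alpha_2\le\cdots$ on $F$ such that every continuous seminorm is bounded by one of them. We claim there is an $n$ with the following property:
$$\text{each }\ell\in F'\text{ satisfies }|\ell|^2\le\alpha_n\alpha_m\text{ for some }m.\tag{6.1}$$

Suppose not, and for every $n\ge2$ pick an $\ell_n$ that violates (6.1). There is a function $G(z,y)$, holomorphic for $z\ne2,3,\dots$, such that $G-\ell_n(y)/(z-n)$ is holomorphic across $z=n$ for each $n$. Under (b) it is the solution of a Cousin problem. Under (a), note that $\bar\partial$ of
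$$\sum_n\chi(9|z-n|^2)\,\frac{\ell_n(y)}{z-n}$$
extends by zero across the poles to a smooth closed form on $E$, and subtract a primitive of this form from the sum.

The function $g(z,y)=\partial G(z,\lambda y)/\partial\lambda|_{\lambda=0}$ is linear in $y$. It is meromorphic in $z$, with at most simple poles and with residues $\ell_n(y)$. If a circle $\Gamma$ avoids the poles, then $G$ is bounded near $\Gamma\times\{0\}$. By Cauchy's estimate, $|g(z,\cdot)|\le\alpha_m$ on $\Gamma$ for some $m$.

Let $n\ge2$ be such an index for the circle $|z|=1$, and $m\ge n$ one for the circle $|z|=R=n^2+\frac12$. The three circles theorem, applied to $g(z,y)\prod_{2\le k\le n^2}(z-k)$ at $z=n$, gives
$$|\ell_n|\le C\alpha_n^{1-\vartheta}\alpha_m^{\vartheta}\le C(\alpha_n\alpha_m)^{1/2},\qquad\vartheta=\frac{\log n}{\log R}<\frac12.$$
This contradicts the choice of $\ell_n$, and proves the claim.

Fix $n$ as in (6.1), and any $k$. The Banach space of $\alpha_k$-bounded linear forms is the union over $m$ of its closed, absolutely convex subsets $\{\ell:|\ell|^2\le\alpha_n\alpha_m\}$. By Baire's theorem one of these contains a ball about $0$. The Hahn–Banach theorem then gives $\alpha_k^2\le C\alpha_n\alpha_m$. Since $k$ is arbitrary, $\alpha_n$ is a norm and $F$ has (DN). Hence so does $E=\mathbb C\times F$. ∎
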